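\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{rk}[lemma]{Remark}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\lie{\mathcal{L}}
\def\cone{\mathcal{C}}
\def\Sch{\mathcal{S}}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\Rm{\mathop{\rm Rm}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\div{\mathop{\rm div}\nolimits}

\numberwithin{equation}{section}

\title{Non-uniqueness of Ricci flow out of K\"ahler cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
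We prove that an asymptotically conical K\"ahler-Ricci expander need not be the only smooth Ricci flow coming out of its cone. In every complex dimension $m\geq 2$, there are K\"ahler cones which are smoothed out both by a K\"ahler expander and by arbitrarily many pairwise non-diffeomorphic, non-K\"ahler gradient expanders. For $m\geq 3$, the cones and all the expanders can be taken to have positive scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

An \textit{expanding Ricci soliton}, or \textit{expander}, consists of a Riemannian manifold $(M^n,g)$ and a vector field $X$ with
\begin{equation}\label{eq:soliton}
\Ric(g)-\frac12\lie_Xg+\frac12 g=0 .
\end{equation}
It is \textit{gradient} when $X=\nabla f$ for a function $f$. A complete gradient expander is \textit{asymptotic to the cone} $(\cone,g_\cone)$, with smooth compact link and radius function $\varrho$, if the complement of a compact set can be identified with $\{\varrho>\varrho_0\}$ in such a way that $|\nabla^i(g-g_\cone)|=O(\varrho^{-2-i})$ for all $i\geq0$. We then call it \textit{asymptotically conical} (AC). The self-similar Ricci flow $(g(t))_{t>0}$ of such an expander is complete and has $|\Rm|\leq C/t$. As $t\to0$ it converges to the cone, in the pointed Gromov-Hausdorff sense and smoothly away from the apex \cite[Section 3.1]{CDS}.

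Following \cite{LT}, we set $\Delta_f=\Delta+\nabla_{\nabla f}$ and $d\mu_f=e^fd\mu_g$, and for symmetric 2-tensors $h$ we write
\begin{equation*}
L_fh=-\Delta_fh-2\Rm\ast h,\qquad Q_f(h)=\int_M\left(|\nabla h|^2-2\langle\Rm\ast h,h\rangle\right)d\mu_f .
\end{equation*}
The \textit{index} of a gradient expander is the largest dimension of a space of compactly supported tensors on which $Q_f$ is negative definite. Linear stability means that the index is zero.

\begin{mtheorem}\label{thm:A}
For all integers $m\geq2$ and $N\geq1$ there exist a K\"ahler cone $(\cone,g_\cone)$ of complex dimension $m$ and smooth, complete gradient expanders $(M_k,g_k,\nabla f_k)$, $0\leq k\leq N$, all asymptotic to $(\cone,g_\cone)$, such that:
\begin{enumerate}[(i)]
\item $g_0$ is K\"ahler;
\item none of $g_1,\dots,g_N$ is K\"ahler for any complex structure;
\item $M_k$ has Euler characteristic $2(m-1)k$.
\end{enumerate}
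\end{mtheorem}

AC expanders are the proposed models for restarting the Ricci flow at a conical singularity \cite{FIK,GS}, so one would like to know when the cone determines the flow. Within K\"ahler geometry the picture is rigid. By the work of Conlon, Deruelle and Sun \cite{CD,CDS}, a K\"ahler cone is the asymptotic cone of a smooth K\"ahler expander exactly when its canonical model is smooth, and this expander is unique. Under additional hypotheses it is also unique among K\"ahler-Ricci flows \cite{Chen}. It is moreover strictly stable under all Riemannian perturbations, as shown by Naff and Ozuch \cite{NO} for $m=2$ and by Lavoyer and Thompson \cite{LT} for every $m$. The stability theorem of \cite{LT} is presented there as a first step towards a larger question: is the K\"ahler expander the only Ricci flow out of its cone, K\"ahler or not? Theorem \ref{thm:A} shows that it need not be, in any complex dimension $m\geq2$.

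The closest earlier result is due to Bamler, Chen and Conlon \cite{BCC}, who found a four-dimensional non-K\"ahler expander with a K\"ahler asymptotic cone. Their cone has a singular canonical model, so there is no smooth K\"ahler expander for their soliton to compete with. The flat cone $\CC^2/\ZZ_k$, $k\geq3$, has both a smooth expander and a static flow coming out of it (see \cite{BC}), but the static flow is singular and both are K\"ahler. Outside the K\"ahler setting, Angenent and Knopf \cite{AK} constructed cones of dimension at least five with arbitrarily many expanders.

Cones of nonnegative scalar curvature are of particular interest, since this is the sign inherited from a shrinking soliton. For $m\geq3$, imposing it does not restore uniqueness.

\begin{mtheorem}\label{thm:B}
The solitons in Theorem \ref{thm:A} can be chosen so that $g_k$ has index at least $k$ and, if $m\geq3$, so that $g_\cone,g_0,\dots,g_N$ all have positive scalar curvature.
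\end{mtheorem}

Deruelle, Ozuch and Schulze \cite[Section 1.2]{DOS} leave open whether an unstable gradient expander of dimension at least four can have positive scalar curvature. Theorem \ref{thm:B} gives examples in every even dimension $n\geq6$. Their unstable manifold theorem also has the following consequence.

\begin{mcor}\label{cor:C}
For $1\leq k\leq N$, the manifold $M_k$ carries a $k$-parameter family of smooth Ricci flows coming out of the K\"ahler cone $(\cone,g_\cone)$, none of which is induced by a gradient expander.
\end{mcor}
\begin{proof}
Consider an AC gradient expander, and let $E$ be the span of the $L^2(d\mu_f)$-eigentensors of $L_f$ with negative eigenvalue. By \cite[Theorem A]{DOS}, every small $h_0\in E$ is the projection to $E$ of $g(1)-g$ for a Ricci flow $(g(t))_{t\in(0,1]}$ which converges smoothly to the cone, away from the apex, as $t\to0$. This flow is not induced by a gradient expander if $h_0\neq0$. For $g_k$ we have $\dim E\geq k$ by Theorem \ref{thm:B}.
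\end{proof}

\begin{rk}
Our competitors are unstable and are not diffeomorphic to the canonical model. We do not decide whether the K\"ahler expander is unique on its own manifold, or unique among stable expanders. Our links have infinite fundamental group, and we do not claim that these cones arise as finite-time singularities.
\end{rk}

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects three general lemmas on expanders. In Section \ref{sec:kahler} we write down a K\"ahler expander with Heisenberg symmetry and take quotients in which a circle of length $4\pi\epsilon$ collapses. At certain points where $\nabla f=0$, such a quotient looks like $S^1\times\RR^3\times\RR^{2m-4}$ at scale $\epsilon$. We will replace the factor $S^1\times\RR^3$ by the Riemannian Schwarzschild metric on $\RR^2\times S^2$, which is Ricci-flat, is not K\"ahler, and has the same geometry at infinity. Section \ref{sec:schw} shows that this metric is nondegenerate in the relevant symmetry class. In Section \ref{sec:gluing} we carry out the gluing. The estimate of \cite{LT} is what makes the linearised operator uniformly invertible away from the bubbles, so the stability of the K\"ahler expander is used to produce its competitors. The correction has Gaussian decay and therefore leaves the cone unchanged.

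The idea of a small black hole competing with a filling that has a non-contractible circle goes back to Hawking and Page \cite{HP}. Small black holes have been glued into solutions of the Einstein equations by Hintz \cite{Hintz} and by LeFloch and Rozoy \cite{LR}. Foscolo \cite{Foscolo} glued ALF spaces into collapsing Ricci-flat metrics. Our use of weighted norms and blow-up arguments is standard in constructions of this kind.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
The real dimension is $2m$, with $m\geq2$, and $R$ denotes scalar curvature. We write $(\Rm\ast h)_{ij}=R_{iklj}h^{kl}$, with the sign for which $\Rm\ast g=\Ric$. Symmetric tensors carry the full tensor norm, and $|\beta|^2=\frac12\beta_{ij}\beta^{ij}$ for a 2-form $\beta$. On a gradient expander we use the standard identities
\begin{equation}\label{eq:identities}
\Delta f=R+m,\qquad \Delta_fR=-R-2|\Ric|^2 .
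\end{equation}

\subsection{Expanding Ricci solitons}
We need the following form of the stability theorem.

\begin{thm}[{\cite[Section 4.2]{LT}}]\label{thm:LT}
On a complete expanding gradient K\"ahler-Ricci soliton, every compactly supported symmetric 2-tensor satisfies
\[
Q_f(h)\geq c_S\int_M|h|^2d\mu_f,\qquad c_S=\min\left\{1,\tfrac12\inf_M(R+m)\right\}.
\]
\end{thm}

\begin{lemma}\label{lem:liouville}
In the setting of Theorem \ref{thm:LT}, suppose that $c_S>0$ and fix $o\in M$. If $L_fh=0$ and $e^{-\delta d(o,\cdot)}h\in L^2(d\mu_f)$ for every $\delta>0$, then $h=0$.
\end{lemma}
\begin{proof}
Choose $\delta^2<c_S$, and put $\psi=e^{-\delta d(o,\cdot)}$ and $\psi_s=\max\{\psi-s,0\}$ for $s>0$. Integration by parts gives
\[
c_S\int\psi_s^2|h|^2d\mu_f\leq Q_f(\psi_sh)=\int|\nabla\psi_s|^2|h|^2d\mu_f\leq\delta^2\int\psi^2|h|^2d\mu_f .
\]
Now let $s\to0$.
\end{proof}

The gluing will first produce a solution of \eqref{eq:soliton} that is not known to be gradient. The next identity settles this point; compare \cite{Der,BC}, where the gradient property is obtained under other hypotheses.

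\begin{lemma}\label{lem:gradient}
Let $(g,X)$ solve \eqref{eq:soliton}, and set $F=R+|X|^2$, $\alpha=X^\flat-dF$ and $\beta=d\alpha$. Then
\[
\nabla^i\left(e^F\beta_{ij}\alpha^j\right)=e^F\left(|\alpha|^2+|\beta|^2\right).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:soliton}, $\beta_{ij}=2R_{ij}+g_{ij}-2\nabla_jX_i$ and $\div X=R+m$. Using the contracted Bianchi identity and commuting derivatives, we get
\[
\nabla^i\beta_{ij}=-\nabla_jR-2R_{ij}X^i,\qquad X^i\beta_{ij}=2R_{ij}X^i+X_j-\nabla_j|X|^2 .
\]
The sum of these two expressions is $\alpha_j$. As $dF=X^\flat-\alpha$, it follows that $\nabla^i(e^F\beta_{ij})=e^F(\alpha_j-\alpha^i\beta_{ij})$. It remains to note that $\alpha^i\beta_{ij}\alpha^j=0$ and $\beta_{ij}\nabla^i\alpha^j=|\beta|^2$.
\end{proof}

The last lemma is of a well-known type, and we include its short proof.

\begin{lemma}\label{lem:positive}
A gradient expander asymptotic to a cone of positive scalar curvature has $R>0$.
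\end{lemma}
\begin{proof}
The function $u=\max\{-R,0\}$ has compact support. By \eqref{eq:identities} and $2|\Ric|^2\geq R^2/m$, it satisfies $u\leq m$ (evaluate at a minimum of $R$) and $\Delta_fu\geq-u+u^2/m$ in the sense of distributions. Integrating against $d\mu_g$, and using $\Delta f=m-u$ where $u>0$, gives $(m-1)\int u(u/m-1)\,d\mu_g\geq0$. So $u$ takes only the values $0$ and $m$, and hence vanishes. The strong maximum principle then gives $R>0$.
\end{proof}

\section{A K\"ahler expander and its collapsed quotients}\label{sec:kahler}

\subsection{The expander}
Let $P=\CC\mathbb P^{m-2}$, and let $S=S^{2m-3}/\ZZ_m$ be the unit circle bundle of $\mathcal O(-m)\to P$. The group $K=U(m-1)$ acts on $S$. Let $\theta$ be the invariant connection form, with period $2\pi$ on the fibres. Then $\omega_P=d\theta$ is the K\"ahler form of a metric $g_P$ with $\Ric(g_P)=\frac{m-1}{m}g_P$. When $m=2$, the base $P$ is a point, $S$ is a circle and $\mathcal O(-m)=\CC$.

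Fix $a>0$. On $\RR^2_{x,y}\times S$ put $\eta=\theta+\frac12x\,dy$, and for $\xi\geq0$ define
\[
v(\xi)=(\xi+2)\left(\xi+\tfrac2m\right)^{m-2},\qquad \Theta(\xi)=\frac1{v(\xi)}\int_0^\xi(s+2)v(s)e^{a(s-\xi)}ds .
\]
Then $\Theta(0)=0$, $\Theta'(0)=2$, and $0<a\Theta<\xi+2$ for $\xi>0$. Up to an exponentially decaying term, $\Theta$ is a rational function of the form $\xi/a+O(1)$. Hence
\begin{equation}\label{eq:g}
g=\frac{d\xi^2}{\Theta}+\Theta\,\eta^2+\frac{\xi+2}{2}(dx^2+dy^2)+\left(\xi+\frac2m\right)g_P
\end{equation}
extends to a smooth complete metric on $\widetilde M=\RR^2\times\mathcal O(-m)$, with $\{\xi=0\}$ as the zero section. Set $f=a(\xi+2)$. This is an instance of the Calabi ansatz, and solitons of this form are well known \cite{FIK,DW}.

\begin{prop}\label{prop:background}
$(\widetilde M,g,\nabla f)$ is an expanding gradient K\"ahler-Ricci soliton. Its curvature is bounded together with all derivatives, and
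\begin{equation}\label{eq:f}
|\nabla f|^2<f,\qquad \Delta_ff=f,\qquad \inf(R+m)>0 .
\end{equation}
\end{prop}
\begin{proof}
Let $\rho_P=\frac{m-1}m\omega_P$. The usual formulae for the Calabi ansatz \cite{HS} show that $g$ is K\"ahler and $\nabla f$ is holomorphic. They give the K\"ahler form, the Ricci form and the complex Hessian of $f$ as
\[
\omega=d\big((\xi+2)\eta\big)-2\rho_P,\qquad \rho=\rho_P-\frac12\,d\left(\frac{(v\Theta)'}{v}\,\eta\right),\qquad i\partial\bar\partial f=\frac a2\,d(\Theta\eta).
\]
So $\rho+\frac12\omega=i\partial\bar\partial f$ follows from $(v\Theta)'/v+a\Theta=\xi+2$, which holds by the choice of $\Theta$. Next, $|\nabla f|^2=a^2\Theta<f$ and $R+m=\Delta f=a(v\Theta)'/v=f-|\nabla f|^2>0$.

As $\xi\to\infty$, the metric $g$ differs by $O(\varrho^{-2})$, with derivatives, from the K\"ahler cone metric
\[
g_\cone=\frac{a\,d\xi^2}{\xi}+\frac\xi a\,\eta^2+\xi\left(\frac{dx^2+dy^2}{2}+g_P\right),\qquad \varrho=2\sqrt{a\xi}.
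\]
The level sets of $\xi$ are homogeneous (see below). So the curvature and its derivatives are bounded and tend to zero as $\xi\to\infty$, and $\inf(R+m)>0$.
\end{proof}

The same formulae give the scalar curvature of the cone:
\begin{equation}\label{eq:Rcone}
R(g_\cone)=\frac{m-1}{\xi}\left(\frac{2(m-2)}m-\frac ma\right).
\end{equation}

\subsection{Symmetries and quotients}
Write points of $\widetilde M$ as $(x,y,p)$ with $p\in\mathcal O(-m)$. Besides the elements of $K$, the following maps preserve $g$, $f$ and $g_\cone$:
\begin{gather*}
Y_t(x,y,p)=(x,y+t,p),\qquad T_s(x,y,p)=(x+s,y,e^{-isy/2}p),\\
\iota(x,y,p)=(-x,y,\bar p).
\end{gather*}
Indeed, $Y_t$ and $T_s$ preserve $\eta$, while $\iota^*\eta=-\eta$. The maps $Y_t$ and $T_s$ are holomorphic and commute with $K$. Their commutator is the rotation of the fibres by the angle $st/2$, which lies in $K$. Also $\iota T_s\iota=T_{-s}$.

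For $\epsilon>0$ and an integer $d\geq1$, the maps $Y_{4\pi\epsilon}$ and $T_{d/\epsilon}$ therefore commute, and we can form
\[
M_{\epsilon,d}=\widetilde M/\langle Y_{4\pi\epsilon},T_{d/\epsilon}\rangle .
\]
This is the total space of a line bundle over the product of an elliptic curve with $P$, so its Euler characteristic is zero. The soliton descends to a smooth K\"ahler expander on $M_{\epsilon,d}$. It is asymptotic to the corresponding quotient $\cone_{\epsilon,d}$ of $g_\cone$, a K\"ahler cone with compact link.

\section{The Lichnerowicz operator of the Schwarzschild metric}\label{sec:schw}

The Riemannian Schwarzschild metric on $\Sch=\RR^2\times S^2$ is
\[
\gamma=V d\tau^2+V^{-1}dr^2+r^2g_{S^2},\qquad V=1-\frac1r,\quad r\geq1,\quad \tau\in\RR/4\pi\ZZ .
\]
It is smooth and Ricci-flat. Take $e_0=V^{-1/2}\partial_\tau$, $e_1=V^{1/2}\partial_r$, and $e_2,e_3$ orthonormal and tangent to the spheres. In this frame the curvature operator is diagonal. The planes $e_0\wedge e_1$ and $e_2\wedge e_3$ have sectional curvature $r^{-3}$, and the other four have $-\frac12r^{-3}$.

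Let $O(2)\subset SO(3)$ be the group generated by the rotations about a fixed axis and a half-turn reversing that axis. Write $Q_0$ for $Q_f$ with $f=0$.

\begin{prop}\label{prop:schw}
\begin{enumerate}[(i)]
\item Let $h$ be a symmetric 2-tensor on $\Sch$, invariant under $\partial_\tau$ and $O(2)$. If $\Delta h+2\Rm\ast h=0$ and $|h|\leq Cr^{-3/4}$, then $h=0$.
\item There is a compactly supported tensor $h_*$, invariant under $\partial_\tau$ and $SO(3)$, with $Q_0(h_*)<0$.
\end{enumerate}
\end{prop}

Part (ii) is the negative mode of Gross, Perry and Yaffe \cite{GPY}, and part (i) belongs to the classical mode analysis \cite{RW,GPY}. We give a direct proof in the form that we need.

\subsection{The higher modes}
For a trace-free $h$ and $i,j\in\{2,3\}$, write
\[
h_{00}=H+U,\quad h_{11}=H-U,\quad h_{01}=W,\quad h_{1i}=A_i,\quad h_{0i}=B_i,\quad h_{ij}=-H\delta_{ij}+\Pi_{ij},
\]
with $\Pi$ trace-free, and put $Z=2H-U$. For fixed $\tau$ and $r>1$ we regard these as tensors on the unit sphere, whose connection we denote by $D$. Define
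\[
I(h)=r^2\int_{S^2}\left(|\nabla_{e_2}h|^2+|\nabla_{e_3}h|^2-2\langle\Rm\ast h,h\rangle\right).
\]

\begin{lemma}\label{lem:modes}
If $h$ is trace-free and lies in the $SO(3)$-isotypic component of degree $\ell\geq2$, then $I(h)\geq0$.
\end{lemma}
\begin{proof}
The sectional curvatures above give
\[
2r^3\langle\Rm\ast h,h\rangle=16H^2+2|A|^2+2|B|^2-4U^2-4W^2-2|\Pi|^2 .
\]
Let $s=\sqrt V$. We have $r\nabla_ie_1=se_i$ and $\nabla_ie_0=0$, and the normal part of $r\nabla_ie_j$ is $-s\delta_{ij}e_1$. Therefore
\begin{align*}
r\nabla_ih_{00}&=D_i(H+U), & r\nabla_ih_{11}&=D_i(H-U)-2sA_i,\\
r\nabla_ih_{01}&=D_iW-sB_i, & r\nabla_ih_{0j}&=D_iB_j+sW\delta_{ij},\\
r\nabla_ih_{1j}&=D_iA_j-s\Pi_{ij}+sZ\delta_{ij}, & r\nabla_ih_{jk}&=D_i\Pi_{jk}-D_iH\delta_{jk}+s(\delta_{ij}A_k+\delta_{ik}A_j).
\end{align*}
Squaring, integrating by parts and using $1/r=1-V$, we find
\begin{equation}\label{eq:I}
\begin{split}
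I(h)=\int_{S^2}\Big(&4|DH|^2+2|DU|^2+4VZ^2-16(1-V)H^2+4(1-V)U^2\\
&+2|DA|^2+(12V-2)|A|^2-8s\langle DZ,A\rangle\\
&+|D\Pi|^2+2|\Pi|^2+8s\langle\div\Pi,A\rangle\\
&+2|DW|^2+4W^2+2|DB|^2+(4V-2)|B|^2-8s\langle DW,B\rangle\Big).
\end{split}
\end{equation}
Put $\lambda=\ell(\ell+1)\geq6$, and let $\|\cdot\|$ be the $L^2(S^2)$ norm. In degree $\ell$, the operator $D^*D$ equals $\lambda$ on functions and $\lambda-1$ on 1-forms. The fourth line of \eqref{eq:I} is thus at least
\[
2(\lambda+2)\|W\|^2+2(\lambda-2+2V)\|B\|^2-8s\sqrt\lambda\,\|W\|\|B\| .
\]
This is nonnegative, because $(\lambda+2)(\lambda-2+2V)-4V\lambda=(\lambda-2)(\lambda+2-2V)\geq0$.

A trace-free symmetric tensor on $S^2$ satisfies $\|D\Pi\|^2+2\|\Pi\|^2=2\|\div\Pi\|^2$, so the third line is at least $-8V\|A\|^2$. The second and third lines together are then at least
\[
(2\lambda-4+4V)\|A\|^2-8s\sqrt\lambda\,\|Z\|\|A\|\geq-\frac{8V\lambda}{\lambda-2+2V}\|Z\|^2\geq-\frac{24V}{2+V}\|Z\|^2 .
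\]
By the Cauchy-Schwarz inequality, the first line is at least
\[
(8+16V)\|H\|^2+(16-4V)\|U\|^2+4V\|Z\|^2\geq\left(\tfrac49(1+2V)(4-V)+4V\right)\|Z\|^2 .
\]
Adding these estimates gives
\[
I(h)\geq\frac{8(4-V)(1-V)^2}{9(2+V)}\|Z\|^2\geq0 .\qedhere
\]
\end{proof}

\subsection{The spherically symmetric mode}
If $h$ is trace-free and invariant under $\partial_\tau$ and $SO(3)$, then $A,B,\Pi$ vanish and $H,U,W$ are functions of $r$. Since $\nabla_{e_0}e_1=(2r^2\sqrt V)^{-1}e_0$, formula \eqref{eq:I} gives
\begin{equation}\label{eq:Qradial}
\begin{split}
\frac{Q_0(h)}{16\pi^2}=\int_1^\infty\Big(&r^2V\left(4H'^2+2U'^2+2W'^2\right)+\frac{2(U^2+W^2)}{r^2V}\\
&+4VZ^2-\frac{16}rH^2+\frac4rU^2+4W^2\Big)dr .
\end{split}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:schw}]
For $H=r^{-2}$ and $U=W=0$, the tensor $h$ is smooth and the right side of \eqref{eq:Qradial} equals $-\frac43$. Cutting off at large $r$ proves (ii).

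Let $h$ be as in (i). Interior estimates, applied after unwrapping the $\tau$-circle, give $|\nabla h|\leq Cr^{-7/4}$. As $\gamma$ is Ricci-flat, $\tr h$ and $\div h$ are harmonic. They tend to zero at infinity, so they vanish by the maximum principle. Each $SO(3)$-isotypic component of $h$ satisfies the same hypotheses as $h$, so we may assume that $h$ has pure degree $\ell$.

If $\ell=1$, then $h=0$, since $O(2)$ fixes no nonzero vector of $\RR^3$. If $\ell\geq2$, pair the equation with $h$ and integrate over $\{r\leq r_0\}$. The boundary term is $O(r_0^{-1/2})$. Letting $r_0\to\infty$ and using Lemma \ref{lem:modes}, we get $\nabla_{e_1}h=0$. Since $h$ decays, $h=0$.

Suppose that $\ell=0$. The $W$-component decouples and enters \eqref{eq:Qradial} with positive coefficients, so the same integration gives $W=0$. The Euler-Lagrange equation of \eqref{eq:Qradial} for $H$ and the equation $\div h=0$ read
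\begin{equation}\label{eq:ode}
(r^2VH')'=2VZ-\frac4rH,\qquad (VU)'=VH'+\frac{2V}rZ .
\end{equation}
By smoothness, $r^2VH'$ and $VU$ vanish at $r=1$. One solution with these properties is
\[
H_0=4r^{-3}-1,\qquad U_0=-2(1-r^{-1})(1-r^{-2}).
\]
Subtract from $(H,U)$ the multiple of $(H_0,U_0)$ which makes $H(1)=0$, and let $b(r)$ be the supremum of $|H|+|U|$ on $[1,r]$ for the resulting pair. For $r\leq2$, the first equation in \eqref{eq:ode} gives $|H'|\leq Cb$, hence $|H|\leq C(r-1)b$. The second then gives $|U|\leq C(r-1)b$. Thus $b=0$ near $r=1$, and $b\equiv0$ by uniqueness for ordinary differential equations. The original pair is therefore a multiple of $(H_0,U_0)$. As $H_0$ does not decay, $h=0$.
\end{proof}

\section{Non-uniqueness}\label{sec:gluing}

Theorems \ref{thm:A} and \ref{thm:B} will follow from this more precise statement.

\begin{thm}\label{thm:main}
Given $m\geq2$ and $a>0$, there is $\epsilon_0>0$ with the following property. For all $0<\epsilon<\epsilon_0$, $d\geq1$ and every positive divisor $k$ of $d$, there is a smooth, complete, non-K\"ahler gradient expander asymptotic to $\cone_{\epsilon,d}$, with Euler characteristic $2(m-1)k$ and index at least $k$.
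\end{thm}

Unless stated otherwise, constants in this section depend only on $m$ and $a$, and on the order of differentiation.

\subsection{An approximate soliton}
Let $\widehat M=\widetilde M/\langle Y_{4\pi\epsilon}\rangle$. Put $j=d/k$ and $T=T_{j/\epsilon}$, which acts on $\widehat M$. Let $G_0$ be the group generated by $K$, $\iota$ and all the $Y_t$, and let $G$ be generated by $G_0$ and $T$. The relations in Section \ref{sec:kahler} show that $G=\bigcup_{i\in\ZZ}T^iG_0$ and that $G$ normalises $K\times\langle T\rangle$.

Set $r=\sqrt{x^2+2\xi}$, and call $\{r<1\}\subset\widehat M$ and its translates under $T$ the \textit{tubes}. They are disjoint for small $\epsilon$, and the stabiliser of $\{r<1\}$ in $G$ is $G_0$. This tube is the associated bundle $S\times_{U(1)}(S^1\times B^3)$ over $P$. Here $S^1=\RR/4\pi\epsilon\ZZ$ has coordinate $y$, the ball $B^3\subset\RR\times\CC$ has coordinates $(x,u)$ with $|u|^2=2\xi$, and $U(1)$ rotates $u$.

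For a $U(1)$-invariant metric $\gamma'$ on a 4-manifold $\mathcal F$, let $[\gamma']$ be the metric on $S\times_{U(1)}\mathcal F$ which is $\gamma'$ on the fibres and $\frac2mg_P$ on the horizontal spaces of $\theta$, the two being orthogonal. For a tensor on a tube, $O(r^\nu)$ will mean that its $i$-th covariant derivative is bounded by $C_ir^{\nu-i}$ for every $i$. If $\gamma_0=dy^2+dx^2+|du|^2$, then \eqref{eq:g} and $\Theta=2\xi+O(\xi^2)$ give
\begin{equation}\label{eq:taylor}
g-[\gamma_0]=O(r^2),\qquad f-2a=O(r^2).
\end{equation}

The metric
\[
\gamma_\epsilon=\left(1-\frac\epsilon r\right)dy^2+\left(1-\frac\epsilon r\right)^{-1}dr^2+r^2g_{S^2},\qquad r\geq\epsilon,
\]
is isometric to $\epsilon^2\gamma$, and $\gamma_\epsilon-\gamma_0=O(\epsilon/r)$ for $r\geq2\epsilon$. In each fibre of the tube, replace $\{r<2\epsilon\}$ by the region $\{r<2\epsilon\}$ of $(\Sch,\gamma_\epsilon)$. This operation is $G_0$-equivariant. Transporting it to the other tubes by $T$ gives a smooth manifold $M'$ with an action of $G$.

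Let $\chi$ be a fixed cut-off function of $r/\epsilon^{1/3}$, equal to $1$ for $r\leq\epsilon^{1/3}$ and to $0$ for $r\geq2\epsilon^{1/3}$. On $M'$ define the $G$-invariant data
\[
g_\epsilon=\chi[\gamma_\epsilon]+(1-\chi)g,\qquad f_\epsilon=2a\chi+(1-\chi)f,\qquad \mathcal E=\Ric(g_\epsilon)-\nabla^2f_\epsilon+\tfrac12g_\epsilon .
\]
We extend $r$ to a $G$-invariant function on $M'$, equal to $1$ outside the tubes.

Fix a real point $p_0\in P$ and normal coordinates $z\in\CC^{m-2}$ for $\frac2mg_P$ centred there. Trivialise $S$ near $p_0$ by radial parallel transport of a real point of the fibre.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item $\mathcal E=O(1)$, and $\mathcal E=0$ where $r\geq2\epsilon^{1/3}$.
\item As $\epsilon\to0$, the metrics $\epsilon^{-2}g_\epsilon$ converge smoothly, in the rescaled coordinates above, to $\Sch\times\RR^{2m-4}$. If $\delta\to0$ and $\delta/\epsilon\to\infty$, then after unwrapping the $y$-circle the metrics $\delta^{-2}g_\epsilon$ converge to the flat space $(\RR^3\setminus\{0\})\times\RR^{2m-3}$.
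\item In both cases, a limit of $G$-invariant tensors is invariant under translations in $y$ and $z$, rotations of $u$, and $(x,u,z)\mapsto(-x,\bar u,\bar z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\epsilon/r\leq r^2$ for $r\geq\epsilon^{1/3}$, \eqref{eq:taylor} gives $g_\epsilon-[\gamma_\epsilon]=O(r^2)$ and $f_\epsilon-2a=O(r^2)$ on the whole tube. In our trivialisation the connection form is $O(|z|)$, and the generator of $U(1)$ is $O(r)$. So where $r$ is comparable to $\delta$ and $|z|\leq C\delta$, the metric $\delta^{-2}g_\epsilon$ differs from the product of $\delta^{-2}\gamma_\epsilon$ with a Euclidean metric by at most $C_i\delta^2$ in $C^i$. This proves (ii). As the product is Ricci-flat and $K$ is transitive on $P$, it also proves (i).

For (iii), the last three symmetries are the limits of $K$ and $\iota$. Indeed, a Killing field from $K$ has the form $b(z)\partial_z+c(z)\partial_{\arg u}$. Multiplied by the scale and written in the rescaled coordinates, it converges to the translation $b(0)\partial_z$, and every translation arises in this way. The scalar matrices in $K$ rotate $u$ and fix $z$, and $\iota$ is the stated involution. Translations in $y$ come from the $Y_t$.
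\end{proof}

\subsection{The linearised operator}
On $M'$, define a scale function and a weight by
\[
\sigma=rf_\epsilon^{-1/2},\qquad w=r^{-3/4}e^{-3f_\epsilon/4}.
\]
By Proposition \ref{prop:background} and the proof of Lemma \ref{lem:local}, we have $|\nabla^i\Rm|\leq C_i\sigma^{-2-i}$ and $|\nabla^{i+1}f_\epsilon|\leq C_i\sigma^{-1-i}$. For a small fixed $c>0$, the functions $\sigma$ and $w$ vary by a bounded factor on each ball $B(p,c\sigma(p))$. Let $|h|_{i,p}$ be the $C^{i,1/2}$ norm of $h$ on this ball, computed after pulling back by the exponential map and scaled so that its $C^0$ part is $\sup|h|_{g_\epsilon}$. Let $\mathcal X$ and $\mathcal Y$ be the Banach spaces of $G$-invariant symmetric 2-tensors with norms
\[
\|h\|_{\mathcal X}=\sup_p\,w(p)^{-1}|h|_{2,p},\qquad \|\phi\|_{\mathcal Y}=\sup_p\,\sigma(p)^2w(p)^{-1}|\phi|_{0,p}.
\]
Let $L=-\Delta_{f_\epsilon}-2\Rm\ast$ be the operator of $(g_\epsilon,f_\epsilon)$. At scale $\sigma$ it is uniformly elliptic with bounded coefficients, including the drift term. So the interior Schauder estimates give
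\begin{equation}\label{eq:schauder}
\|h\|_{\mathcal X}\leq C\left(\|Lh\|_{\mathcal Y}+\sup w^{-1}|h|\right).
\end{equation}

\begin{prop}\label{prop:inverse}
For small $\epsilon$, the map $L:\mathcal X\to\mathcal Y$ is an isomorphism, and $\|L^{-1}\|$ is bounded independently of $\epsilon$ and $j$.
\end{prop}
\begin{proof}
\textit{Step 1: the estimate at infinity.} Let $\Lambda$ bound the operator $2\Rm\ast$ on $(\widetilde M,g)$, and fix $f_0\geq16\Lambda$ so large that $\{f_\epsilon\geq f_0\}$ misses the tubes. On this set $(g_\epsilon,f_\epsilon)=(g,f)$, and for $\nu\in\{\frac12,\frac34\}$, \eqref{eq:f} gives
\begin{equation}\label{eq:barrier}
(\Delta_f+\Lambda)e^{-\nu f}\leq\big(\Lambda-\nu(1-\nu)f\big)e^{-\nu f}\leq-\tfrac18fe^{-\nu f}.
\end{equation}
Let $h\in\mathcal X$, and put $b=\sup_{\{f=f_0\}}w^{-1}|h|+8\|Lh\|_{\mathcal Y}$. By Kato's inequality and \eqref{eq:barrier}, the function $\psi=|h|-be^{-3f/4}$ satisfies $(\Delta_f+\Lambda)\psi\geq0$ where it is positive. Also $\psi\leq0$ on $\{f=f_0\}$, and $e^{f/2}\psi\to0$ as $f\to\infty$. The sublevel sets of $f_\epsilon$ are compact modulo $G$. So if $\psi$ were positive somewhere, $e^{f/2}\psi$ would have a positive interior maximum, which \eqref{eq:barrier} with $\nu=\frac12$ rules out. Hence
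\begin{equation}\label{eq:exterior}
\sup_{\{f_\epsilon\geq f_0\}}w^{-1}|h|\leq\sup_{\{f_\epsilon=f_0\}}w^{-1}|h|+8\|Lh\|_{\mathcal Y}.
\end{equation}

\textit{Step 2: the uniform estimate.} We claim that $\|h\|_{\mathcal X}\leq C\|Lh\|_{\mathcal Y}$ for small $\epsilon$. If not, then by \eqref{eq:schauder} there are $\epsilon_i\to0$, integers $j_i$ and tensors $h_i$ with $\sup w^{-1}|h_i|=1$ and $\|Lh_i\|_{\mathcal Y}\to0$, and the $\|h_i\|_{\mathcal X}$ are bounded. By \eqref{eq:exterior} there are points $p_i\in\{f_{\epsilon_i}\leq f_0\}$ where $w^{-1}|h_i|\geq\frac12$. Put $r_i=r(p_i)$. After passing to a subsequence, one of three cases occurs.

(a) \textit{$r_i$ is bounded away from zero.} Lift $h_i$, on the set $\{r>2\epsilon_i^{1/3}\}$, to $\widetilde M$. Use the maps $T_s$ and $Y_t$ to move $p_i$ into a fixed compact set. The distance between consecutive tubes tends to infinity. So a subsequence converges to a nonzero solution of $L_fh=0$ on $\widetilde M\setminus\Gamma$, where $\Gamma$ is either empty or of the form $\{x=x_0,\ \xi=0\}$. It satisfies $|h|\leq r^{-3/4}e^{-3f/4}$, where $r$ is now comparable to $\min\{1,d(\cdot,\Gamma)\}$.

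Near $\Gamma$ we have $|\nabla h|\leq Cr^{-7/4}$, and $\Gamma$ has codimension three. So $h$ solves the equation across $\Gamma$ as a distribution, and is smooth. The volume form of $g$ is a constant multiple of $v(\xi)\,d\xi\,dx\,dy\,d\mathrm{vol}_S$. Moreover $g\geq dx^2+dy^2$ and $|h|^2e^f\leq r^{-3/2}e^{-f/2}$. Hence $e^{-\delta d(o,\cdot)}h\in L^2(d\mu_f)$ for all $\delta>0$. By Lemma \ref{lem:liouville} and \eqref{eq:f}, $h=0$, a contradiction.

(b) \textit{$r_i\to0$ and $r_i/\epsilon_i\to\infty$.} Use $G$ to move $p_i$ into the fibre over $p_0$ of the tube at $x=0$. Rescale lengths by $r_i^{-1}$ and multiply the size of $h_i$ by $r_i^{3/4}$. The drift term vanishes in the limit. By Lemma \ref{lem:local}, we obtain a nonzero tensor whose components are harmonic functions on $\RR^3\setminus\{0\}$, bounded by $Cr^{-3/4}$. Such functions extend over the origin and decay at infinity, so they vanish. This is again a contradiction.

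(c) \textit{$r_i/\epsilon_i$ is bounded.} Proceeding as in (b) at scale $\epsilon_i$, we obtain a nonzero solution of $\Delta h+2\Rm\ast h=0$ on $\Sch\times\RR^{2m-4}$. It satisfies $|h|\leq Cr^{-3/4}$ and has the symmetries of Lemma \ref{lem:local}(iii). The components involving the Euclidean directions are decaying harmonic functions and 1-forms on $\Sch$, so they vanish by the maximum principle. What remains is a tensor on $\Sch$ invariant under $\partial_\tau$ and $O(2)$. It vanishes by Proposition \ref{prop:schw}(i). This proves the claim.

\textit{Step 3: surjectivity.} Fix $\epsilon$ and $j$. Choose a smooth $G$-invariant function $\zeta\geq0$, supported in $\{f_\epsilon\leq2f_0\}$, so large on $\{f_\epsilon\leq f_0\}$ that
\[
\big(\Delta_{f_\epsilon}+|2\Rm\ast|-\zeta\big)e^{-\nu f_\epsilon}\leq-\tfrac18f_\epsilon e^{-\nu f_\epsilon}\quad\text{on } M',\qquad \nu\in\{\tfrac12,\tfrac34\}.
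\]
Given $\phi\in\mathcal Y$, solve the Dirichlet problems for $(L+\zeta)h=\phi$ on the compact sublevel sets of $f_\epsilon$ in $M'/\langle T\rangle$. The maximum principle used in Step 1 shows that these problems are uniquely solvable, and that the solutions are bounded by a fixed multiple of $e^{-3f_\epsilon/4}$. A limit solves $(L+\zeta)h=\phi$ on $M'/\langle T\rangle$, and by the same maximum principle it is the only solution of size $O(e^{-3f_\epsilon/4})$.

Uniqueness shows first that $h$ is $K$-invariant. It then shows that the lift of $h$ to $M'$ is $G$-invariant, because $G$ normalises $K\times\langle T\rangle$. With the Schauder estimates, $L+\zeta:\mathcal X\to\mathcal Y$ is thus an isomorphism. Multiplication by $\zeta$ is compact, so $L$ is Fredholm of index zero. It is injective by Step 2, and hence an isomorphism.
\end{proof}

\subsection{Solving the soliton equation}

\begin{prop}\label{prop:solve}
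For small $\epsilon$ there is a smooth $h\in\mathcal X$ such that
\[
g'=g_\epsilon+h,\qquad X'=\nabla f_\epsilon+\left(\div h-\tfrac12d\tr h\right)^\sharp
\]
solve \eqref{eq:soliton}, where the operations defining $X'$ are those of $g_\epsilon$. For all $i\geq0$,
\begin{equation}\label{eq:hbound}
\sigma^i|\nabla^ih|\leq C_i\,\epsilon^{11/12}w\leq C_i\,\epsilon^{1/6}e^{-3f_\epsilon/4}.
\end{equation}
\end{prop}
\begin{proof}
We use DeTurck's method. The linearisation of $2\Ric$ at $g_\epsilon$ is
\[
h\mapsto-\Delta h-2\Rm\ast h+\Ric\circ h+h\circ\Ric+\lie_{(\div h-\frac12d\tr h)^\sharp}\,g_\epsilon ,
\]
and $\lie_{\nabla f_\epsilon}h=\nabla_{\nabla f_\epsilon}h+\nabla^2f_\epsilon\circ h+h\circ\nabla^2f_\epsilon$. Therefore
\begin{equation}\label{eq:expansion}
2\Ric(g')-\lie_{X'}g'+g'=2\mathcal E+Lh+\mathcal E\circ h+h\circ\mathcal E+\mathcal N(h).
\end{equation}
The remainder $\mathcal N(h)$ does not involve $f_\epsilon$. It is a sum of contractions of $h\otimes\nabla^2h$, $\nabla h\otimes\nabla h$ and $\Rm\otimes h\otimes h$, with coefficients depending smoothly on $h$. Since $r\geq\epsilon$, we have $w\leq\epsilon^{-3/4}$. So, as long as $\epsilon^{-3/4}(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})$ is small,
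\[
\|\mathcal N(h)-\mathcal N(h')\|_{\mathcal Y}\leq C\epsilon^{-3/4}\left(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X}\right)\|h-h'\|_{\mathcal X}.
\]
By Lemma \ref{lem:local}(i),
\[
\|\mathcal E\|_{\mathcal Y}\leq C(\epsilon^{1/3})^{11/4}=C\epsilon^{11/12},\qquad \|\mathcal E\circ h+h\circ\mathcal E\|_{\mathcal Y}\leq C\epsilon^{2/3}\|h\|_{\mathcal X}.
\]
By Proposition \ref{prop:inverse}, the map
\[
h\mapsto-L^{-1}\big(2\mathcal E+\mathcal E\circ h+h\circ\mathcal E+\mathcal N(h)\big)
\]
thus preserves a ball of radius $C'\epsilon^{11/12}$ in $\mathcal X$, and has Lipschitz constant $O(\epsilon^{1/6})$ there. Its fixed point makes \eqref{eq:expansion} vanish. This equation is elliptic, and Schauder estimates at scale $\sigma$ give smoothness and \eqref{eq:hbound}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group generated by $T^k=T_{d/\epsilon}$ acts freely and properly on $M'$. So $(g',X')$ descends to a smooth complete expander on $M=M'/\langle T^k\rangle$. This manifold is obtained from $M_{\epsilon,d}$ by modifying $k$ tubes. Each modification replaces an $(S^1\times D^3)$-bundle over $P$ by a $(D^2\times S^2)$-bundle over $P$. Since $P$ has Euler characteristic $m-1$, that of $M$ is $2(m-1)k$.

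\textit{The soliton is gradient and has the same cone.} Outside a compact set, $M$ coincides with $M_{\epsilon,d}$. By \eqref{eq:hbound}, $g'-g$ and $X'-\nabla f$ are $O(f^Ce^{-3f/4})$ there, as is each of their derivatives. Let $F,\alpha,\beta$ be the quantities of Lemma \ref{lem:gradient} for $(g',X')$. For $(g,\nabla f)$ they equal $f-m$, $0$ and $0$, by \eqref{eq:identities} and \eqref{eq:f}. Hence $F-f$ is bounded, and $\alpha$ and $\beta$ are $O(f^Ce^{-3f/4})$. Integrate the identity of Lemma \ref{lem:gradient} over $\{f_\epsilon\leq t\}$. The boundary term is $O(t^Ce^{-t/2})$, and letting $t\to\infty$ gives $\alpha=0$. Thus $X'=\nabla^{g'}F$. The decay of $g'-g$ shows that this gradient expander is asymptotic to $\cone_{\epsilon,d}$.

\textit{The soliton is not K\"ahler.} By Lemma \ref{lem:local}(ii) and \eqref{eq:hbound}, $\epsilon^{-2}g'$ converges smoothly to $\Sch\times\RR^{2m-4}$ in each tube, uniformly in $d$ and $k$. Suppose that $g'$ were K\"ahler along a sequence $\epsilon_i\to0$. Then at a point of the limit, some complex structure $J$ on $\RR^4\oplus\RR^{2m-4}$ would commute with all curvature endomorphisms. These span $\mathfrak{so}(4)\oplus0$, since the curvature operator of $\gamma$ is invertible. So $J$ would preserve $\RR^4$ and act on it as a real scalar, which is impossible.

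\textit{The index.} Rescale the tensor $h_*$ of Proposition \ref{prop:schw}(ii) to $\gamma_\epsilon$. Extend it to a $K$-invariant tensor $h_\epsilon$ on one tube, vanishing on horizontal vectors. Its support lies in $\{r\leq C\epsilon\}$. There $|\nabla^{g'}F|=|X'|\leq C\epsilon^{-5/6}$ by \eqref{eq:hbound}. As $F$ is $K$-invariant, its oscillation on this set is $O(\epsilon^{1/6})$. By $K$-invariance, the integrals below reduce to integrals over one fibre, and the smooth convergence above gives
\[
\epsilon^2\,\frac{Q_F(h_\epsilon)}{\int_M|h_\epsilon|^2d\mu_F}\longrightarrow\frac{Q_0(h_*)}{\int_\Sch|h_*|^2d\mu_\gamma}<0\qquad\text{as }\epsilon\to0 .
\]
The $k$ tubes give $k$ such tensors with disjoint supports, so the index is at least $k$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Take $a=m^2$, $d=N!$ and $\epsilon<\epsilon_0$, and let $\cone=\cone_{\epsilon,d}$. Let $(M_0,g_0)$ be the K\"ahler expander on $M_{\epsilon,d}$. For $1\leq k\leq N$, let $(M_k,g_k)$ be given by Theorem \ref{thm:main}. This proves Theorem \ref{thm:A} and the index bound. If $m\geq3$, then $R(g_\cone)>0$ by \eqref{eq:Rcone}, and Lemma \ref{lem:positive} shows that every $g_k$ has positive scalar curvature.
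\end{proof}

\end{document}
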